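# Nekrasov–Okounkov Duality for Local Surfaces and Local Curves, and Intertwining Operators of the Ding–Iohara–Miki Algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Three line bundles on a surface whose product is the canonical bundle define a Calabi–Yau fivefold, and each of them defines a threefold inside it. Nekrasov and Okounkov predicted from M-theory that the K-theoretic stable pair series of these three threefolds are expansions of one rational function. We prove this in all curve classes, for every smooth projective surface and every smooth toric surface. We also prove the corresponding $\mathfrak S_4$ symmetry for four line bundles on a curve of any genus. The local input is a transformation formula obtained from the trace of the Mukadé operator by $S$-duality. Rationality is deduced from the symmetry.

*Key words:* stable pairs; M-theory duality; Nekrasov partition function; Ding–Iohara–Miki algebra

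*2020 Mathematics Subject Classification:* 14N35; 33D52; 81R10

## 1 Introduction

The K-theoretic stable pair series of Nekrasov and Okounkov [NO] is attached to a threefold inside a Calabi–Yau fivefold. Let $S$ be a smooth surface with line bundles satisfying $L_1\otimes L_2\otimes L_3\cong K_S$, and put $Y=\mathrm{Tot}(L_1\oplus L_2\oplus L_3)$. For the threefold $X_i=\mathrm{Tot}(L_i)$ and a curve class $\beta$, the series is
$$
\mathsf Z_{ijk}=\sum_{n}(-1)^{n+L_k\cdot\beta}\,\chi\Big(P_n(X_i,\beta),\ \mathcal O^{\rm vir}\otimes\Big(K^{\rm vir}\otimes\frac{\det\chi(F\otimes L_k)}{\det\chi(F\otimes L_j)}\Big)^{1/2}\Big).\tag{1.1}
$$
Here $\{i,j,k\}=\{1,2,3\}$, $F$ is the universal sheaf, and the torus $t_1t_2t_3=1$ scales the line bundles. See Definition 2.5 for details.

In (1.1), $t_i$ is an equivariant parameter and $(t_k/t_j)^{1/2}$ is the box-counting parameter. The conjecture of [NO] identifies all six series with an index of membranes in $Y$, which does not depend on the ordering. They should therefore be expansions of a single rational function. The purpose of this paper is to prove this prediction.

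**Theorem** (Theorem 3.10). *Let $S$ be a smooth projective surface, a smooth quasi-projective toric surface with its torus action, or the total space of a line bundle over a smooth projective curve with the fibrewise action. For every $\beta$, the six series $\mathsf Z_{ijk}$ are expansions of the same rational function. Its denominator has the form $\mathcal D_1(t_1)\mathcal D_2(t_2)\mathcal D_3(t_3)$, and it is invariant under inversion of all equivariant parameters.*

**Corollary** (Corollary 4.2). *Let $L_1,\dots,L_4$ be line bundles on a smooth projective curve $C$ with product $K_C$. In every degree, the stable pair series of the six threefolds $\mathrm{Tot}(L_i\oplus L_j)$ are expansions of the same rational function.*

Both statements rest on an identity for a series over tuples of partitions. The symbols are explained at the end of this section.

**Definition** (Definition 3.1). Put $c=(1-u)(\omega-u^{-1})$ and $A_{ij}=Q_j\cdots Q_{i-1}u^{i-j}$. With $Q_i=1$ and $\lambda^i=\emptyset$ for $i\ge r$, set
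$$
\mathcal W_r(Q;u,v)=\sum_{\lambda^0,\dots,\lambda^{r-1}}\ \prod_{j=0}^{r-1}(\omega v)^{|\lambda^j|}\,\mathrm{Exp}\Big[\frac{\omega u-Q_j}{M}+\omega(1-u)N_{jj}+c\sum_{i>j}A_{ij}\Big(N_{ij}-\frac1M\Big)\Big].\tag{1.2}
$$

**Theorem** (Theorem 3.5). *We have $\mathcal W_r(Q;u,v)=\mathcal W_r(Q;v,u)$.*

For $r=1$ and $Q_0=0$, the series is evaluated by the summation formula of Carlsson–Nekrasov–Okounkov [CNO] and Rains–Warnaar [RW]. Fukuda, Ohkubo and Shiraishi [FOS2] rederived that formula by taking traces in the $S$-duality formula [FOS1] for intertwiners of the Ding–Iohara–Miki (DIM) algebra. They treated the non-stationary Ruijsenaars functions at $\kappa=t^{-1/N}$ in the same way.

We start from their method. The trace of one Mukadé operator with generic spectral parameters expresses $\mathcal W_r|_{Q_{r-1}=0}$ in theta functions of $u$ with nome $\omega uv$, and this gives the symmetry for $Q_{r-1}=0$. A limit of infinite rank removes that restriction. The series $\mathcal W_r$ is the local contribution of a point of $S$ to (1.1), so $\mathsf Z_{123}$ and $\mathsf Z_{213}$ have a common expansion. Serre duality relates $\mathsf Z_{123}$ to $\mathsf Z_{132}$. After denominators are cleared, the two relations force the series to be a Laurent polynomial.

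We now comment on the physical background and on related works. The theta function formula (Proposition 3.2) equates the partition functions of the five-dimensional $U(r)$ theory with adjoint matter and of M-strings. It is known in physics [HIV, HIKLV], and hidden symmetries of the same web diagrams are studied in [BH]. The new points here are Theorem 3.5, its application to stable pairs, and the rationality argument. The $\mathfrak S_4$ symmetry reflects the enhanced supersymmetry of the M2-brane gauge theory, which was tested on the three-sphere in [KWY].

On the geometric side, [NO] verifies the duality for reduced local curves and in further examples. The K-theoretic vertex is studied in [Ar, KOO], local curves in [Mo2], and the relation to Gromov–Witten theory of fivefolds in [BS, HS]. Rationality of stable pair series has been obtained by wall-crossing in numerical and cohomological settings [Br, To, AJ], and in K-theory for the capped vertex [Sm]. To our knowledge, the duality in all curve classes was known only for special geometries. Our use of nested Hilbert schemes and universality follows [GSY, GT, La].

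We do not construct a moduli space of membranes. We also do not treat the situation in [NO] where the threefold is disconnected.

Section 2 collects the facts that we quote. Section 3 proves the main theorems, except for one step for local curves, which is in Section 4. Two computations with characters are deferred to Appendix A.

### Notation

A bar inverts all variables and dualizes K-theory classes. We put $\mathrm{Exp}[f]=\exp\sum_{n\geq1}\psi_n(f)/n$, where $\psi_n$ raises every variable to the $n$-th power. The symbol $\hat a$ is the multiplicative extension of $\hat a(x)=(x^{1/2}-x^{-1/2})^{-1}$, so that
$$
\hat a(f)=(\det f)^{-1/2}\,\mathrm{Exp}[\bar f]=(-1)^{\operatorname{rk}f}(\det f)^{1/2}\,\mathrm{Exp}[f].\tag{1.3}
$$
Likewise, $\Theta[f]=\mathrm{Exp}[-(f+p\bar f)/(1-p)]$ is the multiplicative extension of $\theta(x)=(x;p)_\infty(p/x;p)_\infty$.

Put $\omega=q_1q_2$ and $M=(1-q_1)(1-q_2)$. For partitions $\lambda,\mu$, set
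$$
B_\lambda=\sum_{(i,j)\in\lambda}q_1^{j-1}q_2^{i-1},\qquad I_\lambda=1-MB_\lambda,\qquad N_{\lambda\mu}=\frac{1-\bar I_\lambda I_\mu}{M}.
$$
We abbreviate $N_{\lambda^i\lambda^j}$ to $N_{ij}$. The Nekrasov character $N_{\lambda\mu}$ is a sum of $|\lambda|+|\mu|$ monomials. With $a,\ell$ the arm and leg lengths, it satisfies
$$
\bar N_{\lambda\mu}=\omega N_{\mu\lambda},\qquad \det N_{\lambda\mu}=\omega^{-|\lambda|}\frac{\det B_\mu}{\det B_\lambda},\qquad \omega N_{\lambda\lambda}=\sum_{\square\in\lambda}\big(q_1^{a+1}q_2^{-\ell}+q_1^{-a}q_2^{\ell+1}\big).\tag{1.4}
$$

## 2 Intertwiners, Mukadé operators, and stable pairs

### 2.1 Mukadé operators and $S$-duality

We follow the normalizations of [FOS2, Section 2], with $q=q_1$, $t=q_2^{-1}$ and $\gamma=\omega^{-1/2}$. Let $\mathcal F$ be the Fock space of the relations $[a_n,a_m]=n\frac{1-q^{|n|}}{1-t^{|n|}}\delta_{n+m,0}$, with degree operator $d$.

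**Definition 2.1.** For Laurent polynomials $f,g$, set
$$
V(f,g)=\exp\Big(-\sum_{n>0}\frac{\psi_n(f)}{n(1-q^n)}a_{-n}\Big)\exp\Big(\sum_{n>0}\frac{\psi_n(g)}{n(1-q^{-n})}a_n\Big).
$$

The standard rules for free bosons give
$$
V(f,g)V(f',g')=\mathrm{Exp}\Big[-\frac{\omega gf'}{M}\Big]V(f+f',g+g'),\qquad
\operatorname{tr}\big(p^dV(f,g)\big)=\mathrm{Exp}\Big[\frac{p}{1-p}\Big(1-\frac{\omega fg}{M}\Big)\Big].\tag{2.1}
$$

**Fact 2.2** ([AFS, FOS2]). *Consider the normalized composition $\Phi^*_\mu\Phi_\lambda$ of the two trivalent DIM intertwiners. Let $z,z'$ be its incoming and outgoing vertical spectral parameters, and let $x,y$ be the horizontal ones, with $zx=z'y$. It equals*
$$
\Phi_{\mu\lambda}(z,z';x,y)=\tau_\lambda\tau^*_\mu\,x^{|\lambda|}y^{-|\mu|}\,\mathrm{Exp}\Big[-\frac{z}{\gamma z'}N_{\mu\lambda}\Big]\,V\Big(zI_\lambda-\gamma z'I_\mu,\ \frac{\bar I_\lambda}{z}-\frac{\gamma\bar I_\mu}{z'}\Big),
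$$
*where*
$$
\tau_\lambda=\prod_{\square\in\lambda}\frac{-\gamma t^{\ell}}{1-q^at^{\ell+1}},\qquad \tau^*_\lambda=\prod_{\square\in\lambda}\frac{q^{a+1}}{1-q^{a+1}t^{\ell}}.
$$

By (1.4),
$$
\tau_\lambda\tau^*_\lambda=\gamma^{-|\lambda|}\,\mathrm{Exp}[\omega N_{\lambda\lambda}].\tag{2.2}
$$

**Definition 2.3.** Given $\boldsymbol x=(x_1,\dots,x_r)$, $\boldsymbol y=(y_1,\dots,y_r)$ and $w_1$, put $w_{l+1}=w_lx_l/y_l$. The Mukadé operators are defined by
$$
T^V=\sum_{\nu^1,\dots,\nu^{r-1}}\ \bigotimes_{l=1}^r\Phi_{\nu^l\nu^{l-1}}(w_l,w_{l+1};x_l,y_l)\qquad(\nu^0=\nu^r=\emptyset),
$$
$$
\langle\boldsymbol\mu|T^H|\boldsymbol\lambda\rangle=\langle0|\,\Phi_{\mu^1\lambda^1}(y_1,x_1;w_2,w_1)\cdots\Phi_{\mu^r\lambda^r}(y_r,x_r;w_{r+1},w_r)\,|0\rangle .
$$

The generalized Macdonald functions give mutually dual graded bases $\langle\mathsf P_{\boldsymbol\lambda}(\boldsymbol x)|$ and $|\mathsf Q_{\boldsymbol\lambda}(\boldsymbol x)\rangle$ for $\mathcal F^{\otimes r}$. They depend rationally on the ratios $x_l/x_m$, and on no other spectral parameters. In degree zero they are the vacua.

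**Fact 2.4** ($S$-duality formula [FOS1, FOS2]). *As formal series in the $x_{l+1}/y_l$,*
$$
\frac{\langle\boldsymbol\mu|T^H|\boldsymbol\lambda\rangle}{\langle\boldsymbol\emptyset|T^H|\boldsymbol\emptyset\rangle}
=(-1)^{|\boldsymbol\lambda|+|\boldsymbol\mu|}\,\frac{\langle\mathsf P_{\boldsymbol\lambda}(\boldsymbol y)|T^V|\mathsf Q_{\boldsymbol\mu}(\boldsymbol x)\rangle}{\langle\boldsymbol 0|T^V|\boldsymbol 0\rangle}.
$$

### 2.2 Stable pairs on local surfaces

We work over $\mathbb C$, with a surface $S$ and a torus $\mathsf A$ of one of three types.

- **(P)** $S$ is smooth and projective, and $\mathsf A$ is trivial.
- **(T)** $S$ is smooth, quasi-projective and toric, and $\mathsf A$ is its dense torus.
- **(C)** $S$ is the total space of a line bundle $L_4$ on a smooth projective curve $C$, and $\mathsf A=\mathbb C^*$ scales the fibres.

The bundles $L_i$ and the isomorphism $L_1\otimes L_2\otimes L_3\cong K_S$ are $\mathsf A$-equivariant. Let $\mathsf T=\mathsf A\times\{t_1t_2t_3=1\}$, and give $L_i$ the additional weight $t_i$. Let $\Bbbk$ be the field generated over $\mathbb Q$ by square roots of the characters of $\mathsf A$. We impose $t_1^{1/2}t_2^{1/2}t_3^{1/2}=1$.

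Fix $0\ne\beta\in H_2(S,\mathbb Z)$. The scheme $P_n(X_i,\beta)$ parametrizes stable pairs $\mathcal O\to F$ with compact support, class $\beta$ and $\chi(F)=n$ [PT1]. It is empty for $n\ll0$, and its $\mathsf T$-fixed locus is projective.

**Definition 2.5.** For an equivariant line bundle $\mathcal L$ on $P=P_n(X_i,\beta)$, put
$$
\chi\big(P,\mathcal O^{\rm vir}\otimes(K^{\rm vir}\otimes\mathcal L)^{1/2}\big)=\sum_{\Sigma}\int_{[\Sigma]^{\rm vir}}\hat A(T^{\rm vir}_{\rm fix})\,\operatorname{ch}\big(\hat a(T^{\rm vir}_{\rm mov})\,\mathcal L^{1/2}\big).\tag{2.3}
$$
Here $\Sigma$ runs over the $\mathsf T$-fixed components, and $\hat A$ is the multiplicative class of $x/(e^{x/2}-e^{-x/2})$. Define $\mathsf Z_{ijk}$ by (1.1).

When the square root exists, (2.3) is the virtual localization and Riemann–Roch formula [FG, Qu]. Up to sign conventions, (1.1) is the series of [NO]. Its $n$-th term is a monomial independent of $n$, times $(t_k/t_j)^{n/2}$, times a rational function of $t_i^{1/2}$. Hence
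$$
\mathsf Z_{ijk}\in\Bbbk(t_i^{1/2})((t_j^{-1/2})).
$$

For the threefold $X_1$, we use the notation
$$
u=L_1^{-1},\qquad v=L_2^{-1},\qquad\omega=K_S,\qquad\text{so that }L_3=\omega uv .
$$
Write $\chi_S$ for the derived pushforward along $S$. Serre duality reads $\overline{\chi_S(f)}=\chi_S(\omega\bar f)$. A fixed point whose local coordinates have characters $q_1,q_2$ contributes $f/M$ to $\chi_S(f)$.

Regard $F$ as a sheaf on $S$. The virtual tangent class $\chi(\mathcal O,F)+\chi(F,\mathcal O)-\chi(F,F)$, computed on $X_1$, becomes
$$
T^{\rm vir}=\chi_S\big(F-u^{-1}\bar F-(1-u^{-1})F\bar F\big).\tag{2.4}
$$

A pair fixed by the fibre scaling has $F=\bigoplus_{j<r}F_j\otimes u^j$, where $\mathcal O_S\to F_0\to F_1\to\cdots$ is a chain of stable pairs on $S$. The derived dual of $[\mathcal O_S\to F_j]$ has the form $J_j=\mathcal I_{Z_j}(D_j)$, with $D_j$ an effective divisor and $Z_j$ a finite subscheme. Thus fixed pairs correspond to chains
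$$
\mathcal O_S=J_r\subset J_{r-1}\subset\dots\subset J_0,\qquad \sum_j[D_j]=\beta,\qquad D_{r-1}\neq0.\tag{2.5}
$$
Substitute $F=\sum_{j<r}u^j(1-\bar J_j)$ in (2.4). With $\mathcal J=\sum_{j<r}u^{-j}J_j$, the result telescopes to
$$
T^{\rm vir}=\chi_S\big(u^{r-1}\mathcal J-u^{-r}\bar{\mathcal J}-(1-u^{-1})\bar{\mathcal J}\mathcal J\big).\tag{2.6}
$$
We put $m_j=\mathcal O(-D_j)$, with $m_j=1$ for $j\ge r$, and $Q_j=m_{j+1}/m_j$.

**Fact 2.6** ([PT2]). *In case (T), the $\mathsf T$-fixed locus consists of reduced isolated points. They are the chains (2.5) of $\mathsf A$-invariant sheaves.*

In case (P), fix the classes $[D_j]$ and the lengths $n_j$ of the $Z_j$, with $n_r=0$. Set $H_{\boldsymbol n}=\prod_jS^{[n_j]}$. Let $\mathcal B$ be the product of the Hilbert schemes of curves in the classes $[D_j-D_{j+1}]$. It has a virtual class with tangent class $T\mathcal B=\sum_j\chi_S(Q_j-1)$. Put
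$$
\mathsf E_j=\chi_S(Q_j)-\chi_S(\bar J_{j+1}J_j),
$$
a class of rank $n_j+n_{j+1}$ on $H_{\boldsymbol n}\times\mathcal B$. By (2.6), we have $T^{\rm vir}_{\rm fix}=T\mathcal B+TH_{\boldsymbol n}-\sum_j\mathsf E_j$.

**Fact 2.7** (Gholampour–Thomas [GT]). *In case (P), the fixed locus is the disjoint union of the nested Hilbert schemes of chains (2.5). The virtual class of each pushes forward to*
$$
\prod_{j=0}^{r-1}c_{n_j+n_{j+1}}(\mathsf E_j)\cap\big([H_{\boldsymbol n}]\times[\mathcal B]^{\rm vir}\big).
$$

The cycle constructed in [GT] on the nested Hilbert scheme has the virtual tangent class just displayed. It therefore agrees with the cycle in (2.3), by Siebert's formula [Si].

## 3 Proofs of main theorems

### 3.1 Trace of the Mukadé operator and theta functions

In Sections 3.1 and 3.2, the symbols $u,v,Q_j$ are indeterminates. We put
$$
p=\omega uv,\qquad c=(1-u)(\omega-u^{-1}),\qquad A_{ij}=Q_j\cdots Q_{i-1}u^{i-j}.
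$$

**Definition 3.1.** Define $\mathcal W_r(Q_0,\dots,Q_{r-1};u,v)$ by (1.2), and set $\mathcal Y_r=\mathcal W_r|_{Q_{r-1}=0}$.

The part of the exponent in (1.2) of degree zero in $u$ is $\omega N_{jj}-Q_jN_{j+1,j}$. All other terms have positive degree. Hence $\mathcal W_r\in\mathbb Q(q_1,q_2)[Q][[u,v]]$, and its constant term is $1$.

We can write
$$
\mathcal Y_r=\mathrm{Exp}\Big[\frac{r\omega u-Q_0-\dots-Q_{r-2}}{M}\Big]\,\mathcal N_r,\tag{3.1}
$$
$$
\mathcal N_r=\sum_{\boldsymbol\lambda}(p/u)^{|\boldsymbol\lambda|}\,\mathrm{Exp}\Big[\omega(1-u)\sum_jN_{jj}+c\sum_{j<i<r}A_{ij}\Big(N_{ij}-\frac1M\Big)\Big].
$$
Then $\mathcal N_r$ is a power series in $p$ and the $A_{j+1,j}$, whose coefficients are Laurent polynomials in $u$.

**Proposition 3.2.** *We have $\mathcal N_1=\mathrm{Exp}\big[\frac{p}{1-p}(1-c/M)\big]$ and*
$$
\mathcal N_r=\mathcal N_1^{\,r}\sum_{\nu^1,\dots,\nu^{r-1}}\ \prod_{l=1}^{r-1}\frac{Q_{r-1-l}^{|\nu^l|}}{\Theta[\omega N_{\nu^l\nu^l}]}\ \prod_{l=1}^{r}\Theta\big[\omega u\,N_{\nu^l\nu^{l-1}}\big]\qquad(\nu^0=\nu^r=\emptyset).\tag{3.2}
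$$

*Proof.* Take $x_{l+1}/x_l=uQ_{r-1-l}$ and $y_l=ux_l/\gamma$. Then $z/(\gamma z')=\omega u$ in every factor of $T^V$ and of $T^H$.

We first show that the two denominators in Fact 2.4 are equal. For $r=1$ both are $1$, and the bases do not depend on spectral parameters. So the case $r=1$ of Fact 2.4 gives
$$
\langle0|\Phi_{\nu^l\nu^{l-1}}(w_l,w_{l+1};x_l,y_l)|0\rangle=(-1)^{|\nu^l|+|\nu^{l-1}|}\langle\mathsf P_{\nu^{l-1}}|\Phi_{\emptyset\emptyset}(y_l,x_l;w_{l+1},w_l)|\mathsf Q_{\nu^l}\rangle .
$$
Multiply over $l$ and sum over the $\nu^l$. The signs cancel, and we obtain $\langle\boldsymbol0|T^V|\boldsymbol0\rangle=\langle\boldsymbol\emptyset|T^H|\boldsymbol\emptyset\rangle$.

Since $\boldsymbol y$ is proportional to $\boldsymbol x$, the two bases in Fact 2.4 are dual to each other. Therefore
$$
\operatorname{tr}(p^dT^V)=\sum_{\boldsymbol\lambda}p^{|\boldsymbol\lambda|}\langle\boldsymbol\lambda|T^H|\boldsymbol\lambda\rangle.\tag{3.3}
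$$

Consider the right-hand side. By (2.2), the scalar in the $l$-th factor is $u^{-|\lambda^l|}\mathrm{Exp}[\omega(1-u)N_{ll}]$. Its vertex operator is $V(f_l,g_l)$, where
$$
f_l=\gamma x_l(\omega u-1)I_{\lambda^l},\qquad g_l=\gamma x_l^{-1}(u^{-1}-1)\bar I_{\lambda^l}.
$$
By (2.1), two factors $l<m$ contribute $\mathrm{Exp}[c\,(x_m/x_l)(N_{lm}-1/M)]$. After relabelling $l\mapsto r-l$, the right-hand side of (3.3) is $\mathcal N_r$.

Now consider the left-hand side. For the vertex operator $V(f,g)$ in $\Phi_{\mu\lambda}$, we have
$$
-\omega fg/M=-c/M+\omega N_{\lambda\lambda}+N_{\mu\mu}-u^{-1}N_{\lambda\mu}-\omega uN_{\mu\lambda}.
$$
Using (2.1) and (1.4), we get
$$
\operatorname{tr}(p^d\Phi_{\mu\lambda})=\tau_\lambda\tau_\mu^*\,x^{|\lambda|}y^{-|\mu|}\,\Theta[\omega uN_{\mu\lambda}]\,\mathrm{Exp}\Big[\frac{p}{1-p}\Big(1-\frac cM+\omega N_{\lambda\lambda}+N_{\mu\mu}\Big)\Big].
$$
Each $\nu^l$ occurs in two adjacent factors. By (2.2), the terms depending on $\nu^l$ alone combine to
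$$
\Big(\frac{x_{l+1}}{\gamma y_l}\Big)^{|\nu^l|}\frac{1}{\Theta[\omega N_{\nu^l\nu^l}]}=\frac{Q_{r-1-l}^{|\nu^l|}}{\Theta[\omega N_{\nu^l\nu^l}]}.
$$
The case $r=1$ gives the formula for $\mathcal N_1$, and the general case gives (3.2). ∎

**Proposition 3.3.** *The series $\mathcal Y_r$ is symmetric in $u$ and $v$.*

*Proof.* Write the sum in (3.2) as $\sum_{\boldsymbol d}Q^{\boldsymbol d}e_{\boldsymbol d}(u)$, with $p$ fixed. By (3.1),
$$
\mathcal Y_r=\mathrm{Exp}\Big[r\,\frac{\omega(u+v)-(q_1+q_2)p}{M(1-p)}-\frac{Q_0+\dots+Q_{r-2}}{M}\Big]\sum_{\boldsymbol d}Q^{\boldsymbol d}e_{\boldsymbol d}(u).
$$
The first factor is symmetric. It remains to prove $e_{\boldsymbol d}(p/\omega u)=e_{\boldsymbol d}(u)$.

Put $n=|\boldsymbol d|$. The function $e_{\boldsymbol d}$ is a finite linear combination of products of $2n$ factors $\theta(xu)$. By (1.4), the product of the $x$'s in each term is $\omega^n$. Since $\theta(px)=-x^{-1}\theta(x)$, it follows that
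$$
e_{\boldsymbol d}(pu)=(\omega u^2)^{-n}e_{\boldsymbol d}(u).\tag{3.4}
$$

Next, apply $u\mapsto1/\omega u$ while fixing $p$ and the $A_{j+1,j}$. This preserves $c$. The monomials of $\omega N_{\lambda\lambda}$ come in pairs $x,\omega/x$, and $u^{-1}(1-ux)(1-\omega u/x)$ is preserved as well. Hence every term of $\mathcal N_r$ is invariant. The coefficient of $\prod_jA_{j+1,j}^{d_j}$ in $\mathcal N_r/\mathcal N_1^r$ is $u^{-n}e_{\boldsymbol d}(u)$, so
$$
e_{\boldsymbol d}(1/\omega u)=(\omega u^2)^{-n}e_{\boldsymbol d}(u).\tag{3.5}
$$
Replacing $u$ by $1/\omega u$ in (3.4) and using (3.5), we obtain $e_{\boldsymbol d}(p/\omega u)=e_{\boldsymbol d}(u)$. ∎

### 3.2 Limit of infinite rank

Let $\mathcal I_\lambda\subset R=\mathbb C[x,y]$ be the monomial ideal of $\lambda$. Its character is $I_\lambda/M$.

**Lemma 3.4.** *Let $Q=q_1^{-a}q_2^{-b}$ with $a,b\geq0$. Then $\mathrm{Exp}[-QN_{\mu\lambda}]=0$ unless $x^ay^b\mathcal I_\mu\subset\mathcal I_\lambda$.*

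*Proof.* We have $QN_{\mu\lambda}=\chi(R,QR)-\chi(\mathcal I_\mu,Q\mathcal I_\lambda)$. The first term contains the trivial character once. If the inclusion fails, there is no invariant homomorphism $\mathcal I_\mu\to Q\mathcal I_\lambda$. Also $\mathrm{Ext}^2(\mathcal I_\mu,-)=0$. So the trivial character occurs in $QN_{\mu\lambda}$ with positive multiplicity. ∎

**Theorem 3.5.** *We have $\mathcal W_r(Q;u,v)=\mathcal W_r(Q;v,u)$.*

*Proof.* Fix $n$, and let $K>r+n$. Specialize $\mathcal Y_K$ at $Q_r=\dots=Q_{K-2}=1$. By Lemma 3.4, only tuples with $\lambda^r\subset\lambda^{r+1}\subset\dots\subset\lambda^{K-1}$ contribute. If $|\boldsymbol\lambda|\le n$, this forces $\lambda^i=\emptyset$ for $r\le i<K-n$.

For $j<r$ and $i\geq K-n$, the term $cA_{ij}$ is divisible by $u^{K-n-r}$. Modulo this power of $u$, the factors with $j<r$ in (1.2) are therefore those of $\mathcal W_r$. The factors with $j\ge r$ are those of $\mathcal Y_{K-r}$ at $Q=(1,\dots,1)$. Hence
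$$
\mathcal Y_K(Q_0,\dots,Q_{r-1},1,\dots,1)\equiv\mathcal W_r(Q)\,\mathcal Y_{K-r}(1,\dots,1)\mod(v^{n+1},u^{K-n-r}).
$$
Thus $\mathcal W_r$ is the $(u,v)$-adic limit of the ratios $\mathcal Y_K(Q,1,\dots,1)/\mathcal Y_{K-r}(1,\dots,1)$. Each ratio is symmetric by Proposition 3.3. ∎

For example, take $r=1$ and $Q_0=q_1^{-1}$. Only columns contribute, and the $q$-binomial theorem gives
$$
\mathcal W_1=\mathrm{Exp}\Big[\frac{\omega uv-q_2u-q_2v}{1-q_2}\Big].
$$
This is the local form of the formula of [NO] for a reduced smooth curve.

### 3.3 Exchange of two line bundles

We return to the notation of Section 2.2.

**Proposition 3.6.** *Expand the coefficients of $\mathsf Z_{123}$ at $t_1=\infty$, and those of $\mathsf Z_{213}$ at $t_2=\infty$. The two resulting series are equal. They are finite sums of monomials in $t_1^{\pm1/2},t_2^{\pm1/2}$ times elements of $\Bbbk[[t_1^{-1},t_2^{-1}]]$.*

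Only finitely many sequences of classes $[D_j]$ occur in (2.5). We compare the two series one sequence at a time. Put
$$
\phi=\sum_ju^j(1-m_j),\qquad h=\sum_{j<r}\Big(\omega u-Q_j-c\sum_{i>j}A_{ij}\Big).
$$
The geometric tail in $h$ is summed by $c\sum_{i\ge r}A_{ij}=(\omega-u^{-1})A_{rj}$.

Let $T^{\rm pert}$ be (2.4) with $F$ replaced by $\phi$, and let $T^{\rm inst}=T^{\rm vir}-T^{\rm pert}$. Split $T^{\rm pert}=T_0+T_++T_-$ according to the sign of the exponent of $u$. By (2.6), $T_0=\sum_j\chi_S(Q_j-1)$, which does not involve $L_1$ or $L_2$. Finally, put
$$
\mathcal L^{\rm inst}=\det\chi_S\big((L_3-L_2)(F-\phi)\big).
$$

The proof uses three lemmas. The first two are proved in Appendix A.

**Lemma 3.7.** *We have*
$$
(-1)^{\operatorname{rk}\chi_S(\phi)}\,\hat a(T_++T_-)\,\det\chi_S\big((L_3-L_2)\phi\big)^{1/2}=\varepsilon\,\Lambda^{1/2}\,\mathrm{Exp}[\chi_S(h)].
$$
*Here $\varepsilon$ is a sign and $\Lambda$ is an equivariant line bundle. Both $\varepsilon$ and the equivariant class $c_1(\Lambda)$ are symmetric in $L_1$ and $L_2$.*

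**Lemma 3.8.** *Let $S=\mathbb C^2$, let the $m_j$ be arbitrary characters, and let $J_j=m_j^{-1}\mathcal I_{\lambda^j}$. Then*
$$
(-1)^{|\boldsymbol\lambda|}\,\hat a(T^{\rm inst})\,(\mathcal L^{\rm inst})^{1/2}\,\mathrm{Exp}[h/M]
$$
*is the summand of (1.2) indexed by $\boldsymbol\lambda$.*

The third lemma is the universality principle of [EGL], for families of line bundles. Fix finitely many line bundles on $S\times\mathcal B$, and let $\mathcal M$ range over the monomials in them and in $K_S$. Take a polynomial in the Chern characters of the classes $\chi_S(\mathcal M)$ and $\chi_S(\bar{\mathcal I}_{Z_i}\mathcal I_{Z_j}\mathcal M)$, and integrate it over $H_{\boldsymbol n}$. We call the result, an element of $H^*(\mathcal B)$, a *tautological integral*. We allow $Z_i=\emptyset$.

The same integrals are defined by localization when $S$ is a disjoint union of planes. In that case each plane carries independent torus weights for its coordinates and for the line bundles.

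**Lemma 3.9.** *A polynomial relation among tautological integrals that holds for all disjoint unions of planes holds for every projective surface $S$ and every $\mathcal B$.*

*Proof.* By Grothendieck–Riemann–Roch, a tautological integral is a sum of integrals over spaces $H_{\boldsymbol n}\times S^m$. The integrands are polynomials in the Chern characters of the universal ideals and in classes pulled back from $S^m\times\mathcal B$.

The recursion of [EGL, Sections 2–3] lowers one $n_j$ and adds one factor $S$. See [GNY, Section 5] for products of Hilbert schemes. It uses only the two proper maps from $S^{[n-1,n]}$ and the projection formula. It is therefore unaffected by classes pulled back from $S^m\times\mathcal B$, and it is valid equivariantly.

The recursion ends with an integral over a power of $S$ of a universal polynomial in diagonals and pulled-back classes. So every tautological integral is a universal polynomial in the classes $\kappa_P=\int_SP$. Here $P$ is a monomial in $c_1(S)$, $c_2(S)$ and the first Chern classes of the line bundles.

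For a union of planes, $\kappa_P$ is the sum over the planes of $P/c_2$. The functions $P/c_2$ with $P\ne c_2$ are linearly independent modulo constants. Hence any finitely many of the corresponding $\kappa_P$ are algebraically independent when there are sufficiently many planes. The remaining class $\kappa_{c_2}$ is the number of planes, which takes infinitely many values. Thus the relation holds identically in the $\kappa_P$. ∎

*Proof of Proposition 3.6 in cases (T) and (P).* Note that $\chi(F)=\operatorname{rk}\chi_S(\phi)+\sum_jn_j$.

In case (T), fix invariant compact divisors $D_j$. A choice of invariant $Z_j$ is a tuple of partitions at each fixed point $x\in S$. By Lemma 3.4, tuples violating (2.5) contribute zero, so we may sum over all tuples. By Fact 2.6 and Lemmas 3.7 and 3.8, the contribution of $(D_j)$ to $\mathsf Z_{123}$ is
$$
(-1)^{L_3\cdot\beta}\,\varepsilon\,\Lambda^{1/2}\,\hat a(T_0)\prod_{x\in S^{\mathsf A}}\mathcal W_r\big(Q|_x;u|_x,v|_x\big).\tag{3.6}
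$$
This is symmetric in $L_1,L_2$ by Lemma 3.7 and Theorem 3.5.

In case (P), Fact 2.7 and Lemma 3.7 show that the contribution of the classes $[D_j]$ is
$$
(-1)^{L_3\cdot\beta}\,\varepsilon\int_{[\mathcal B]^{\rm vir}}\hat A(T\mathcal B)\,\operatorname{ch}(\Lambda^{1/2})\,\mathcal W_S,
$$
where
$$
\mathcal W_S=\operatorname{ch}\mathrm{Exp}[\chi_S(h)]\sum_{\boldsymbol n}(-1)^{|\boldsymbol n|}\int_{H_{\boldsymbol n}}\hat A(TH_{\boldsymbol n})\prod_j\frac{c_{n_j+n_{j+1}}(\mathsf E_j)}{\hat A(\mathsf E_j)}\,\operatorname{ch}\big(\hat a(T^{\rm inst}_{\rm mov})(\mathcal L^{\rm inst})^{1/2}\big).
$$
This expression makes sense for arbitrary line bundles $m_j,L_1,L_2$. Expand it in $t_2^{-1}$ and then in $t_1^{-1}$. Each homogeneous component of each coefficient is a polynomial in tautological integrals.

For a union of planes, localization and Lemma 3.8 identify $\mathcal W_S$ with the product of the series $\mathcal W_r$ of the planes. In that case $\mathcal W_S$ is a power series in $t_1^{-1},t_2^{-1}$, and it is symmetric under $(L_1,t_1)\leftrightarrow(L_2,t_2)$ by Theorem 3.5. Lemma 3.9 transfers both properties to $S$. ∎

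Case (C) is deduced from case (T) in Section 4.

### 3.4 Rationality

**Theorem 3.10.** *Let $S$ be of type (P), (T) or (C). There are nonzero $\mathcal D_i\in\Bbbk[t_i^{\pm1}]$ and a Laurent polynomial $G$ in $t_1^{1/2},t_2^{1/2}$ over $\Bbbk$ with the following property. For every ordering $(i,j,k)$, the series $\mathsf Z_{ijk}$ is the expansion of*
$$
\mathsf R_\beta=\frac{G}{\mathcal D_1(t_1)\mathcal D_2(t_2)\mathcal D_3(t_3)}
$$
*at $t_j=\infty$ with $t_i$ fixed. Moreover, $\bar{\mathsf R}_\beta=\mathsf R_\beta$.*

We need two further lemmas.

**Lemma 3.11.** *The bar of the $n$-th term of $\mathsf Z_{ijk}$ is the $n$-th term of $\mathsf Z_{ikj}$.*

*Proof.* In (2.3), invert the characters and act on $H^{2d}$ by $(-1)^d$. The class $\hat A$ is even, and $\hat a(\bar f)=(-1)^{\operatorname{rk}f}\hat a(f)$. So the bar replaces $\mathcal L$ by $\mathcal L^{-1}$ and multiplies by $(-1)^{\operatorname{rk}T^{\rm vir}}$. Since $\operatorname{rk}T^{\rm vir}=-(L_j+L_k)\cdot\beta$, this sign turns $(-1)^{L_k\cdot\beta}$ into $(-1)^{L_j\cdot\beta}$. ∎

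**Lemma 3.12.** *There is a nonzero $\mathcal D_i=\bar{\mathcal D}_i\in\Bbbk[t_i^{\pm1}]$, independent of $n$, whose product with each term of $\mathsf Z_{ijk}$ and of $\mathsf Z_{ikj}$ is a Laurent polynomial.*

*Proof.* Take $(i,j,k)=(1,2,3)$. Let $\mathrm{Ch}$ be the Chow variety of compact cycles of class $\beta$ in $X_1$. It is quasi-projective, has projective fixed locus, and does not depend on $n$.

Embed $\mathrm{Ch}$ equivariantly as a closed subvariety of a smooth variety, and apply the localization formula there. The denominators come from the normal bundles of the fixed components, and their multiplicities are bounded in terms of the dimension. So one Laurent polynomial $\mathcal D_1$ in $t_1$ and the characters of $\mathsf A$ clears the denominator of $\chi(\mathrm{Ch},\mathcal G)$ for every equivariant coherent sheaf $\mathcal G$. Multiplying it by its bar, we may assume $\bar{\mathcal D}_1=\mathcal D_1$.

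The equivariant Grothendieck group of coherent sheaves on $P=P_n(X_1,\beta)$ is generated, over the representation ring, by the structure sheaves of normalizations of invariant subvarieties. Each such normalization maps properly and equivariantly to $\mathrm{Ch}$. Hence $\mathcal D_1$ also clears the denominator of $\chi(P,\mathcal G)$ for every equivariant coherent class $\mathcal G$.

It remains to treat the square root. By (2.4) and Serre duality, the line bundle under the square root in (1.1) is $\mathcal A^2\otimes\mathcal N$, where
$$
\mathcal A=\det\chi(F\otimes L_2)^{-1},\qquad \mathcal N=\det\chi_S\big((1-L_1)F\bar F-(1-L_2)(1-L_3)F\big).
$$
As $F$ has rank zero on $S$, Grothendieck–Riemann–Roch expresses $c_1(\mathcal N)$ through $c_1(F)$ and the $c_1(L_l)$ alone. On a fixed component, $c_1(F)=\sum_jD_j$. So the torus $t_1t_2t_3=1$ acts on $\mathcal N$ by the same character on all fixed components. Remove this character from $\mathcal N$.

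By localization, the function $s\mapsto\chi(P,\mathcal O^{\rm vir}\otimes\mathcal A\otimes\mathcal N^s)$ is then a finite sum of polynomials in $s$ times $s$-th powers of characters of $\mathsf A$. Its value at $s=1/2$ is therefore a $\Bbbk$-linear combination of its values at integers. Those values have denominator dividing $\mathcal D_1$. The statement for $\mathsf Z_{132}$ follows from Lemma 3.11. ∎

*Proof of Theorem 3.10.* Put $G_{ijk}=\mathcal D_1\mathcal D_2\mathcal D_3\,\mathsf Z_{ijk}$. By Lemma 3.12, its coefficients are Laurent polynomials in $t_i^{1/2}$. It is thus a formal sum of monomials, and no direction of expansion in $t_i$ has to be chosen.

Proposition 3.6, applied to each ordering of the line bundles, gives $G_{ijk}=G_{jik}$. Lemma 3.11 gives $G_{ijk}=\bar G_{ikj}$. Using these alternately, we find
$$
G_{123}=G_{213}=\bar G_{231}=\bar G_{321}=G_{312}=G_{132}=\bar G_{123}.
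$$
By Proposition 3.6, the exponents of $t_1$ and $t_2$ in $G_{123}$ are bounded above. Since $G_{123}=\bar G_{123}$, they are also bounded below. Hence $G_{123}$ is a bar-invariant Laurent polynomial $G$, and the displayed chain shows that all six $G_{ijk}$ equal $G$. ∎

**Remark 3.13.** For $(L_1,L_2,L_3)=(K_S,\mathcal O,\mathcal O)$, the series $\mathsf Z_{123}$ is the refined stable pair series of the Calabi–Yau threefold $\mathrm{Tot}(K_S)$. Theorem 3.10 shows that it is rational and invariant under inversion of the box-counting parameter. It also identifies it with a twisted stable pair series of $S\times\mathbb C$.

## 4 Case of local curves

Let $S$ be of type (C), let $g$ be the genus of $C$, and let $\beta=n[C]$. Each $L_i$ is pulled back from $C$, up to a character. Put $d_i=\deg L_i$, so that $d_1+\dots+d_4=2g-2$.

An $\mathsf A$-invariant chain (2.5) has $D_j=\lambda_{j+1}C$ for a partition $\lambda$ of $n$. Let $\mathsf Z^\lambda_{ijk}$ be the contribution of $\lambda$.

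**Fact 4.1** (Monavari [Mo1]). *The $\mathsf T$-fixed locus belonging to $\lambda$ is a disjoint union of double nested Hilbert schemes of $C$, indexed by the reverse plane partitions $\pi$ of shape $\lambda$. Each is the zero locus of a section of a tautological bundle on a product of symmetric powers of $C$. Its virtual class is the localized Euler class of that bundle. The universal sheaf is a sum of line bundles $L_1^{-a}L_4^{-b}\otimes\mathcal O(\mathcal Z_{ab})$, where the $\mathcal Z_{ab}$ are sums of universal divisors.*

*Proof of Proposition 3.6 in case (C).* We claim that $\mathsf Z^\lambda_{123}$ is a multiplicative function on the lattice of vectors $(1-g,d_1,\dots,d_4)$ satisfying the relation above.

The term $\pi=0$ is a product of fixed factors raised to Euler characteristics of line bundles on $C$. So it is multiplicative.

Divide by this term. By Fact 4.1, each coefficient of the quotient is an integral of tautological classes over a product of symmetric powers. Pulling back to a Cartesian power of $C$ shows that it is a universal polynomial in $g$ and the $d_i$. This remains true for disconnected $C$. The quotient has constant term $1$ and is multiplicative under disjoint unions, so its logarithm is linear. This proves the claim, and the same argument applies to $\mathsf Z^\lambda_{213}$.

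The lattice is generated by its vectors with $g=0$. For these, $S$ is toric. We apply (3.6) to $D_j=\lambda_{j+1}C$ and then set the rotation parameter of $\mathbb P^1$ equal to $1$. This is allowed because the $\mathsf T$-fixed components are projective.

So for $g=0$ the expansions of $\mathsf Z^\lambda_{123}$ and $\mathsf Z^\lambda_{213}$ agree. They are a nonzero constant times a monomial times a power series in $t_1^{-1},t_2^{-1}$ with constant term $1$. Such series form a group, so the assertion follows for all $g$ by multiplicativity. ∎

Now let the torus $t_1t_2t_3t_4=1$ act on $L_1\oplus\dots\oplus L_4$. For $\{l,i,j,k\}=\{1,2,3,4\}$, let $\mathsf Z_{li|jk}$ be the series (1.1) of the threefold $\mathrm{Tot}(L_l\oplus L_i)$ in degree $n$, twisted by $L_j$ and $L_k$.

**Corollary 4.2.** *For every genus and every $n$, all the series $\mathsf Z_{li|jk}$ are expansions of the same rational function of $t_1^{1/2},\dots,t_4^{1/2}$.*

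*Proof.* Apply Theorem 3.10 to $S=\mathrm{Tot}(L_l)$. It shows that $\mathsf Z_{li|jk}$ is the expansion of a rational function that depends only on $l$. By definition $\mathsf Z_{li|jk}=\mathsf Z_{il|jk}$, so this function does not depend on $l$ either. ∎

## A Some combinatorial formulas

### A.1 Proof of Lemma 3.7

Put $\phi_j=1-m_j$ and $\sigma=\sum_{i>j}\phi_i\bar\phi_ju^{i-j}$. Sorting (2.4) by powers of $u$ gives
$$
T_+=\chi_S\Big(\phi-\phi_0+(u^{-1}-1)\sigma-\sum_j\phi_{j+1}\bar\phi_j\Big),\qquad
\bar T_-=\chi_S\Big(-\omega u\phi+\omega(u-1)\sigma+\omega u\sum_j\phi_j\bar\phi_j\Big).
$$
Use $\phi_i\bar\phi_j=m_i/m_j+\phi_i-1/m_j$ and $-c\sum_{d\ge1}u^d=1-\omega u$. Then the sum of the two arguments is
$$
(1-\omega u)\phi-\phi_0-c\,\sigma-\sum_j\phi_{j+1}\bar\phi_j+\omega u\sum_j\phi_j\bar\phi_j=h .
$$
By (1.3), the formula of the lemma therefore holds with
$$
\varepsilon=(-1)^{\operatorname{rk}\chi_S(\phi)+\operatorname{rk}T_+},\qquad\Lambda=\det\chi_S\big(h+(\omega uv-v^{-1})\phi\big).
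$$

The Chern character of $(u^{-1}-1)\sigma$ starts in degree $3$, so its pushforward has rank zero. Hence $\varepsilon$ is the parity of the rank of $\chi_S(\phi_0+\sum_j\phi_{j+1}\bar\phi_j)$. This does not involve $L_1$ or $L_2$.

The class $c_1(\Lambda)$ is the integral over $S$ of the degree $3$ part of $\operatorname{ch}(\cdot)\operatorname{td}(S)$. The term $c\sigma$ starts in degree $4$ and does not contribute. Omitting also the terms independent of $u$ and $v$, we are left with
$$
(1-v^{-1})(1+\omega uv)\sum_ju^j\phi_j+\omega u\sum_j\phi_j\bar\phi_j .
$$
Let $\delta_j,\xi,\eta,w$ be the equivariant first Chern classes of $\mathcal O(D_j),u,v,\omega$. Since $\operatorname{td}(S)=1-w/2+\cdots$, the degree $3$ part is
$$
\sum_j\Big((2j+1)\,\delta_j\,\xi\eta-\delta_j^2\,(\xi+\eta+w/2)\Big).
$$
This is symmetric in $\xi$ and $\eta$. ∎

### A.2 Proof of Lemma 3.8

Put
$$
\mathbf U=\sum_j\omega N_{jj},\qquad \mathbf V=\sum_{j<i<r}A_{ij}N_{ij},\qquad\mathbf X=\sum_jA_{rj}B_{\lambda^j}.
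$$
By (2.6) and (1.4),
$$
T^{\rm inst}=(1-u^{-1})\big(\bar{\mathbf U}+\mathbf V+\omega^{-1}\bar{\mathbf V}\big)+\omega^{-1}\bar{\mathbf X}-u^{-1}\mathbf X.
$$
By (1.3), each monomial $x$ contributes to $\hat a(T^{\rm inst})$ as follows.

- Each of the $2|\boldsymbol\lambda|$ monomials of $\mathbf U$ contributes $u^{-1/2}\,\mathrm{Exp}[(1-u)x]$.
- Each monomial of $\mathbf V$ contributes $\mathrm{Exp}[cx]$.
- Each of the $|\boldsymbol\lambda|$ monomials of $\mathbf X$ contributes $-(\omega u)^{1/2}\,\mathrm{Exp}[(\omega-u^{-1})x]$.

Moreover, $\chi_S(F-\phi)$ has rank $|\boldsymbol\lambda|$, so $\mathcal L^{\rm inst}=(\omega uv^2)^{|\boldsymbol\lambda|}$. Hence
$$
(-1)^{|\boldsymbol\lambda|}\,\hat a(T^{\rm inst})\,(\mathcal L^{\rm inst})^{1/2}=(\omega v)^{|\boldsymbol\lambda|}\,\mathrm{Exp}\big[(1-u)\mathbf U+c\mathbf V+(\omega-u^{-1})\mathbf X\big].
$$
Finally, $(\omega-u^{-1})\mathbf X=c\sum_{j<r\le i}A_{ij}N_{ij}$. Multiplying by $\mathrm{Exp}[h/M]$ gives the summand of (1.2). ∎
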